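\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\BG}{\mathbf G}
\newcommand{\BH}{\mathbf H}
\newcommand{\BJ}{\mathbf J}
\newcommand{\BQ}{\mathbf Q}
\newcommand{\BT}{\mathbf T}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fast computation of Laplace eigenvalues]{Fast computation of high-frequency Laplace eigenvalues by Gaussian coherent states}
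\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cost of computing high eigenvalues of the Laplacian on a closed smooth manifold of
dimension $d\geq2$. Using Gaussian coherent states, we show that the spectrum at frequencies
close to $k$ is encoded, to any algebraic accuracy, in a computable Hermitian matrix of size
$k^{d-1+\eps}$ with $k^\eps$ entries per row. It follows that all the eigenvalues in a
frequency window of unit length, with their multiplicities and indices, can be computed in
$k^{2d-2+\eps}$ expected operations of exact arithmetic. Nested dissection needs $k^{3d-3}$
operations for a single eigenvalue, or $k^{\omega(d-1)}$ with matrix multiplication of exponent
$\omega>2$. On a surface, we obtain the $n$-th eigenpair in $n^{1+\eps}$ operations, which is
essentially the size of the output, and the first $n$ eigenvalues in $n^{3/2+\eps}$ operations.
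Nothing is assumed about the geodesic flow or the spacing of the eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

High eigenvalues of the Laplacian are the basic data of numerical work in quantum chaos and
spectral geometry. They are expensive to compute, because they are closely packed and their
eigenfunctions oscillate rapidly. We refer to \cite{Nigam} for an overview of the subject and
to \cite{CCF} for recent numerical work on surfaces.

Our model problem is posed on a closed smooth Riemannian manifold $M$ of dimension $d\geq2$.
Given $n$, we wish to compute the $n$-th solution of
\begin{equation}\label{eq_model}
-\Delta u_j=\lambda_ju_j,\qquad 0=\lambda_1<\lambda_2\leq\dots
\end{equation}
By Weyl's law, the frequency $k=\sqrt{\lambda_n}$ is of order $n^{1/d}$, and a frequency window
of unit length contains on average about $k^{d-1}$ eigenvalues. Sampling $u_n$ on a grid takes
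about $k^d\simeq n$ numbers. We ask for an error $k^{-m}$, where $m$ is fixed but arbitrary, so
that the accuracy is far finer than the mean spacing. The question is how the cost grows with
$k$, and in particular whether it can be almost proportional to the size of the output. For a
general metric this was, to our knowledge, not known in any dimension $d\geq2$. We prove that
it can on every surface, and we lower the best exponent known to us in every dimension.

Our starting point is an idea of Chaumont-Frelet, Dolean and Ingremeau \cite{CDI}, pursued with
Wilson bases in \cite{CIP}. They place Gaussian coherent states on a lattice of spacing about
$k^{-1/2}$ in phase space, and keep only those within $k^{-1/2+\eps}$ of the characteristic set
of the operator. These $k^{d-1/2+\eps}$ states approximate the solution of a plane-wave
scattering problem to all orders. Eigenvalue problems are not considered in \cite{CDI}. The
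same selection captures the eigenfunctions of frequency $k$, but this is not yet enough:
tridiagonalising a sparse matrix of size $k^{d-1/2}$ costs $k^{2d-1}$ operations, which is
$n^{3/2}$ on a surface.

We therefore remove another half dimension. Let $\varphi$ be a bump function whose Fourier
transform has small support, and let $G=\varphi((-\Delta-k^2)/k)$. Applying $G$ to a coherent
state averages it along a short piece of geodesic. We show that the $k^{1/2}$ states lined up
along one such piece are mapped by $G$ into a space of numerical dimension $k^\eps$.
Compressing these groups one at a time gives our first result: an explicit Hermitian matrix
$\BH$ with
\begin{equation}\label{eq_intro_model}
\operatorname{size}\BH\lesssim k^{d-1+\eps},\qquad
\text{entries per row}\lesssim k^{\eps},\qquad
\operatorname{spec}\BH=\operatorname{spec}G^2+O(k^{-m}).
\end{equation}
The last relation holds with multiplicities, once $\operatorname{spec}\BH$ is padded with
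zeros. Thus no eigenvalue is lost and none is spurious. Our second result is that all the
eigenvalues with $|\sqrt{\lambda_j}-k|\leq1$, together with their indices $j$, are computed in
\begin{equation}\label{eq_intro_cost}
O(k^{2d-2+\eps})
\end{equation}
operations. The same bound covers the computation of one eigenfunction.

Let us compare \eqref{eq_intro_model} and \eqref{eq_intro_cost} with the existing approaches.

Volume methods, such as high-order finite elements, apply to any metric and need at least $k^d$
unknowns. A factorisation by nested dissection \cite{George} counts the eigenvalues below a
given shift, so that bisection locates $\lambda_n$. Up to factors $k^\eps$, the cost is
$k^{3d-3}$. It drops to $k^{\omega(d-1)}$ with a matrix multiplication algorithm of exponent
$\omega$ (see \cite{AY}), and every known algorithm has $\omega>2$. This is the best previous
bound for general metrics that we are aware of.

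Boundary methods and methods of particular solutions use about $k^{d-1}$ unknowns. They require
explicit local solutions, as on Euclidean domains or hyperbolic surfaces \cite{SU}. Their
matrices are dense and depend nonlinearly on the eigenvalue. On star-shaped Euclidean domains,
the scaling method \cite{VS,BH} extracts a whole window of eigenvalues from one dense problem,
at a cost $k^{3d-3}$ and with an accuracy that depends on the width of the window.

Semiclassical methods suggest that $k^{d-1}$ is the right dimension for any metric.
Bogomolny's transfer operator \cite{Bogomolny} acts on a Poincar\'e section and has this
effective size, but it is a formal leading-order approximation. Rigorous versions exist near
one closed orbit \cite{SZ}, and for open systems whose trapped set is topologically
one-dimensional \cite{NSZ}. The matrix $\BH$ is not a transfer operator, but it achieves the
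same reduction on every closed manifold and to all orders. Table \ref{table_costs} collects the
costs for general metrics.

\begin{table}[ht]
\centering
\begin{tabular}{|l|ccc|}
\hline
 & nested dissection & with fast multiplication & this work\\
\hline
Size of the matrix & $k^d$ & $k^d$ & $k^{d-1}$\\
One eigenvalue & $k^{3d-3}$ & $k^{\omega(d-1)}$ & $k^{2d-2}$ (whole window)\\
$\lambda_n$ on a surface & $n^{3/2}$ & $n^{\omega/2}$ & $n$\\
\hline
\end{tabular}
\medskip
\caption{Sizes and operation counts, up to factors $k^\eps$}
\label{table_costs}
\end{table}

Several ingredients besides \cite{CDI} are borrowed. The propagation of coherent states is
classical \cite{Hagedorn,CR}, and so is the sparsity of propagators in wave packet frames
\cite{CD}. Functions concentrated along pieces of orbits have been used as a basis, on
heuristic grounds, in the physics literature \cite{Vergini}. Covers of the cosphere bundle by
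thin tubes are central to the geodesic beams of Canzani and Galkowski \cite{CG}. Krylov methods
as exact solvers for sparse matrices, after a random modification, are familiar from
\cite{Wiedemann}. We find the indices by Turing's method \cite{Turing}, which was adapted to
the modular surface in \cite{BP}. The new points are the sparse factorisation of $G^2$ and the
resulting complexity bounds.

All the costs above count operations in exact arithmetic. We do not bound the bit complexity,
and we report no numerical experiments.

Section \ref{sec_setting} fixes the setting and states the results. The matrix $\BH$ is
constructed in Section \ref{sec_proof} and applied to \eqref{eq_model} in Section
\ref{sec_application}. Appendix \ref{sec_appendix} contains the computations on Gaussian
states.

\section{Setting and main results}\label{sec_setting}

\subsection{Notations}

The manifold $(M,g)$ is closed, connected and $C^\infty$, and $(u_j)$ is an orthonormal basis
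of eigenfunctions. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of
$L^2(M)$, and also use $\|\cdot\|$ for Euclidean and operator norms. For large $k$ we set
\[
\hbar=1/k,\qquad P=-\hbar^2\Delta-1,\qquad p(x,\xi)=|\xi|_g^2-1,\qquad U(t)=e^{-\ii tP/\hbar}.
\]
The eigenvalues of $P/\hbar$ are $s_j=(\lambda_j-k^2)/k$. The Hamiltonian flow of $p$ is
denoted by $\Phi_t$, and $\CO(y,T)=\{\Phi_ty;\ |t|\leq T\}$. We fix a Riemannian distance
$\dist$ on $T^*M$. We shall use the sharp Weyl law \cite{Hormander},
\begin{equation}\label{eq_weyl}
\#\{j;\ \lambda_j\leq k^2\}=c_Mk^d+O(k^{d-1}).
\end{equation}

We fix $\eps\in(0,1/8)$ and introduce three scales,
\[
r=\hbar^{1/2-\eps},\qquad \delta=\hbar^{1/2+\eps},\qquad \tau=\hbar^{1/2+2\eps}.
\]
Constants $C,c>0$ may depend on $M$, $\eps$ and the accuracy exponent $m$, but not on $k$. The
symbol $O(\hbar^\infty)$ means $O(\hbar^L)$ for every $L$. The symbol $O^*(k^\sigma)$ denotes a
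quantity bounded by $Ck^{\sigma+C_d\eps}$, where \emph{$C_d$ depends only on $d$}. Since $m$
never affects these exponents, we are free to increase it in the course of a proof.

\subsection{The frame of Gaussian coherent states}

Fix finitely many charts $\Omega_\alpha$, identified with open subsets of $\R^d$, in which the
volume form is $\varrho_\alpha\,\dd x$. Choose real cut-offs
$\chi_\alpha\in C_c^\infty(\Omega_\alpha)$ with $\sum_\alpha\chi_\alpha^2=1$, and finite unions
of closed cubes $K_\alpha\subset\Omega_\alpha$ containing $\supp\chi_\alpha$ in their interior.
Let $Z$ be the set of indices $z=(\alpha,x_0,\xi_0)$ with $(x_0,\xi_0)\in\delta\Z^{2d}$ and
$x_0\in K_\alpha$. We also regard $z$ as a point of $T^*M$, and we define
\[
\Psi_z(x)=\Big(\frac{\delta^2}{2\pi\hbar}\Big)^{d/2}
\frac{\chi_\alpha(x)}{\varrho_\alpha(x)^{1/2}}\,(\pi\hbar)^{-d/4}
e^{-\frac{|x-x_0|^2}{2\hbar}}e^{\frac{\ii}{\hbar}\xi_0\cdot(x-x_0)}.
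\]
This lattice is slightly finer than the one in \cite{CDI}. The frame is then tight up to
$O(\hbar^\infty)$, and no dual frame has to be computed. As in \cite{CDI}, we retain the indices
\[
\Lambda=\{z\in Z;\ |p(z)|\leq r\}.
\]
Define $B:\C^\Lambda\to L^2(M)$ by $Bc=\sum_{z\in\Lambda}c_z\Psi_z$, and let $\Pi=BB^*$. The set
$\{|p|\leq Cr\}$ has volume $O(r)$, so that
\begin{equation}\label{eq_card}
|\Lambda|\leq Cr\delta^{-2d}=O^*(k^{d-1/2}).
\end{equation}
Scanning the lattice points with $|\xi_0|\leq C$ lists $\Lambda$ in $O^*(k^d)$ operations.

\subsection{The filter and the cost model}

Fix a small rational $t_0\in(0,1/2)$, depending only on $M$ and the atlas, such that $10t_0$ is
less than the injectivity radius. Two further smallness conditions appear in Appendix
\ref{sec_appendix}. Let $\kappa(t)=\exp(-1/(t_0^2-t^2))$ for $|t|<t_0$, and $\kappa(t)=0$
otherwise. We set
\[
\varphi(s)=\int_\R\kappa(t)e^{-\ii st}\,\dd t,\qquad \psi=\varphi^2,\qquad
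G=\varphi(P/\hbar)=\int_\R\kappa(t)U(t)\,\dd t .
\]
The function $\varphi$ is real, even and Schwartz, and $\|G\|\leq1$. Since $\kappa\geq0$, the
function $\psi$ has a strict global maximum at $0$, with $\psi''(0)<0$. We may therefore fix
$a\in(0,1)$ such that
\begin{equation}\label{eq_psi}
\psi'(s)\leq-cs\quad\text{for }0\leq s\leq a,\qquad 0\leq\psi(s)\leq\psi(a)\quad\text{for }s\geq a.
\end{equation}

Costs are measured in exact real arithmetic. We charge one unit for each arithmetic operation,
comparison, square root, exponential, sine or cosine, for drawing a random bit, and for
rounding a number of size $k^{O(1)}$ to an integer. The manifold is known through its atlas. At
unit cost, one may test whether a point lies in a chart, or evaluate at a point a metric
coefficient, a transition map, a cut-off, or a derivative of bounded order of one of these.
Apart from such calls, our algorithms depend on $M$, $\eps$ and $m$ through finitely many
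rational parameters. Randomness affects only the running time, and the output is always correct.

\subsection{Statement of the results}

\begin{theorem}[Sparse model of a spectral window]\label{th_model}
Let $m\in\N$. For $k$ large enough, a deterministic algorithm computes in $O^*(k^d)$ operations
a matrix $\BT\in\C^{\Lambda\times\nu}$ and the matrix $\BH=\BT^*\BT$, where $\nu=O^*(k^{d-1})$.
Every row of $\BT$ and of $\BH$ has $O^*(1)$ nonzero entries, and $X=B\BT$ satisfies
\begin{equation}\label{eq_factor}
\|XX^*-G^2\|+\|X^*X-\BH\|\leq k^{-m}.
\end{equation}
In particular, the eigenvalues of $\BH$, in decreasing order and padded with zeros, differ by at
most $k^{-m}$ from the decreasing rearrangement of $(\psi(s_j))_{j\geq1}$.
\end{theorem}

By \eqref{eq_weyl}, the exponent $d-1$ in the size of $\BH$ cannot be lowered.

\begin{theorem}[Eigenvalues in a window]\label{th_window}
Let $\eps>0$ and $m\in\N$. For $k$ large enough, one can compute with expected cost
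$O(k^{2d-2+\eps})$ a list of pairs $(j,\widetilde\lambda_j)$ such that
$|\widetilde\lambda_j-\lambda_j|\leq k^{-m}$, and which contains every $j$ with
$|\sqrt{\lambda_j}-k|\leq1$.
\end{theorem}

\begin{corollary}[Cost in terms of the index]\label{cor_index}
Let $\eps>0$ and $m\in\N$. The eigenvalue $\lambda_n$ can be computed up to $n^{-m}$ with
expected cost $O(n^{2-2/d+\eps})$. All the $\lambda_j$ with $j\leq n$ can be computed, each up
to $j^{-m}$, with expected total cost $O(n^{2-1/d+\eps})$.
\end{corollary}

\begin{theorem}[Eigenfunctions]\label{th_function}
Let $\eps>0$ and $m\in\N$. For $n$ large enough, one can compute with expected cost
$O(n^{2-2/d+\eps})$ a table with the following property. There is a function
\[
u\in\operatorname{span}\{u_j;\ |\lambda_j-\lambda_n|\leq n^{-m}\},\qquad\|u\|=1,
\]
whose value at any given point is obtained from the table, up to $n^{-m}$, in $O(1)$ operations.
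\end{theorem}

\begin{remark}[Surfaces]
If no other distinct eigenvalue lies within $n^{-m}$ of $\lambda_n$, then $u$ is an exact
eigenfunction. For $d=2$, we obtain $\lambda_n$ and the values of $u$ on a grid with a fixed
number of points per wavelength in $O(n^{1+\eps})$ operations. Such a grid has about $n$
points, so the exponent $1$ is optimal for this task.
\end{remark}

\section{Proof of Theorem \ref{th_model}}\label{sec_proof}

\subsection{Preliminary results on Gaussian states}

Let $y=(x_0,\xi_0)$, where $x_0$ lies in a fixed compact subset of a chart and $\xi_0$ is
bounded. A \emph{packet at $y$} is a function supported in a fixed compact subset of this
chart, of the form
\begin{equation}\label{eq_packet}
v(x)=\hbar^{-d/4}e^{\frac{\ii}{\hbar}\xi_0\cdot(x-x_0)}f(w),\qquad w=\hbar^{-1/2}(x-x_0),
\end{equation}
where $f$ stays in a bounded subset of the Schwartz space as $\hbar$ and $y$ vary. For
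$z\in\Lambda$, the state $\Psi_z$ is a packet at $z$. The next three propositions are variants
of known facts, and are proved in Appendix \ref{sec_appendix}.

\begin{proposition}[Almost tight frame]\label{prop_frame}
We have $\sum_{z\in Z}(\cdot,\Psi_z)\Psi_z=I+O(\hbar^\infty)$ in operator norm. In particular,
$\|B\|\leq1+O(\hbar^\infty)$.
\end{proposition}

\begin{proposition}[Localisation]\label{prop_local}
Let $L\in\N$. If $v$ and $v'$ are packets at $y$ and $y'$, then
\begin{equation}\label{eq_orth}
|(v,v')|\leq C_L\big(1+\hbar^{-1/2}\dist(y,y')\big)^{-L}.
\end{equation}
For all $z=(\alpha,x_0,\xi_0)\in Z$, we have
\begin{equation}\label{eq_power}
\|(P-p(z))^L\Psi_z\|\leq C_L\big(\hbar^{1/2}(1+|\xi_0|^2)\big)^L.
\end{equation}
\end{proposition}

\begin{proposition}[Propagation]\label{prop_prop}
Let $m\in\N$. For $z\in\Lambda$ and $|t|\leq t_0$, there is a packet $\Psi_z^t$ at $\Phi_tz$
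with $\|U(t)\Psi_z-\Psi_z^t\|\leq C\hbar^m$. For a given $z$, the points $\Phi_tz$ with
$t\in\tau\Z\cap[-t_0,t_0]$ are computed up to $O(\hbar^m)$ in $O(\tau^{-1})$ operations. After
this computation, for each such $t$ and each $b\in\Lambda$ with $\dist(b,\Phi_tz)\leq Cr$, the
product $(\Psi_z^t,\Psi_b)$ is obtained up to $O(\hbar^m)$ in $O^*(1)$ operations.
\end{proposition}

The following lemma adapts the main mechanism of \cite{CDI} to the filter $G$.

\begin{lemma}[Micro-localisation of the filter]\label{lem_micro}
We have $\|G(I-\Pi)\|=\|(I-\Pi)G\|=O(\hbar^\infty)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop_frame} and the bound $\|\Psi_z\|\leq C$, it suffices to prove that
$\sum_{z\notin\Lambda}\|G\Psi_z\|=O(\hbar^\infty)$.

Let $z\notin\Lambda$ with $|\xi_0|\leq k$. We split $\Psi_z$ by the spectral theorem, according
to whether or not $|P-p(z)|\leq|p(z)|/2$. On the first part we have $|P|\geq r/2$, so that
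$|\varphi(P/\hbar)|\leq C_L(\hbar/r)^L$. By \eqref{eq_power}, the norm of the second part is at
most
\[
C_L\Big(\frac{\hbar^{1/2}(1+|\xi_0|^2)}{|p(z)|}\Big)^L\leq C_L\hbar^{\eps L},
\]
because $1+|\xi_0|^2\leq C(1+|p(z)|)$ and $|p(z)|>r$. There are only $k^{O(1)}$ such indices.

If $|\xi_0|>k$, we integrate by parts against $e^{\ii\xi_0\cdot x/\hbar}$ and use elliptic
regularity. For every $v\in L^2(M)$, this gives
\[
|(Gv,\Psi_z)|\leq C_L|\xi_0|^{-2L}\|(P+2)^LGv\|\leq C_L|\xi_0|^{-2L}\|v\|.
\]
The sum of $|\xi_0|^{-2L}$ over these indices is smaller than any given power of $\hbar$ when
$L$ is large.
\end{proof}

\subsection{The matrix of the filter}

Let $\BG=B^*GB$. This Hermitian matrix has entries $\BG_{bz}=(G\Psi_z,\Psi_b)$ for
$b,z\in\Lambda$.

For $y\in T^*M$ with $|p(y)|\leq1/2$, let $\CN(y)$ be the set of
$(\alpha,x_0,\xi_0)\in\Lambda$ such that $y$ lies over $\Omega_\alpha$ and its coordinates are
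within $r$ of $(x_0,\xi_0)$. This set is listed in $O^*(1)$ operations, and for $b\in\Lambda$,
\begin{equation}\label{eq_neigh}
\dist(b,y)\leq cr\quad\Longrightarrow\quad b\in\CN(y)\quad\Longrightarrow\quad\dist(b,y)\leq Cr.
\end{equation}
In the algorithm, $\CN(\Phi_tz)$ is formed with the computed value of $\Phi_tz$. This only
changes the constants in \eqref{eq_neigh}.

\begin{lemma}[Assembly]\label{lem_assembly}
In $O^*(k^d)$ operations, one can compute a matrix $\widetilde\BG$ such that
$\|\widetilde\BG-\BG\|\leq\hbar^m$, and $\widetilde\BG_{bz}=0$ unless
$\dist(b,\CO(z,t_0))\leq Cr$.
\end{lemma}

\begin{proof}
By Poisson summation,
\[
\tau\sum_{t\in\tau\Z}\kappa(t)U(t)=\varphi_\tau(P/\hbar),\qquad
\varphi_\tau(s)=\sum_{l\in\Z}\varphi(s+2\pi l/\tau).
\]
The difference $\varphi_\tau-\varphi$ is bounded, and it is $O(\hbar^\infty)$ for
$|s|\leq\pi/\tau$. Let $z\in\Lambda$. Where $|P|>\pi\hbar/\tau$, we have
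$|P-p(z)|\geq\hbar^{1/2-2\eps}$, so the corresponding spectral component of $\Psi_z$ is
$O(\hbar^\infty)$ by \eqref{eq_power}. Proposition \ref{prop_prop} then yields
\[
\BG_{bz}=\tau\sum_{t\in\tau\Z}\kappa(t)(\Psi_z^t,\Psi_b)+O(\hbar^m).
\]
The terms with $b\notin\CN(\Phi_tz)$ are $O(\hbar^\infty)$ by \eqref{eq_orth} and
\eqref{eq_neigh}. We drop them, and compute the others with Proposition \ref{prop_prop}. The
cost is $|\Lambda|\tau^{-1}O^*(1)=O^*(k^d)$. The error in operator norm is
$O(|\Lambda|\hbar^m)$, and we conclude by increasing $m$.
\end{proof}

\subsection{Grouping the states into tubes}

We partition $\Lambda$ greedily. As long as some index is unassigned, we pick one, call it
$z_i$, and let $\Lambda_i$ consist of all the unassigned indices in
\[
\bigcup_{t\in\tau\Z\cap[-t_0,t_0]}\CN(\Phi_tz_i).
\]
This costs $O^*(k^d)$ operations. The flow is Lipschitz for bounded times. Hence, if the
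constant $C_1$ is large enough, the set
\[
\Lambda_i^+=\{b\in\Lambda;\ \dist(b,\CO(z_i,2t_0))\leq C_1r\}
\]
contains $\Lambda_i$ and the support of every column $z\in\Lambda_i$ of $\widetilde\BG$.

\begin{lemma}[Index sets]\label{lem_tubes}
There are at most $Ck^{d-1}$ groups, and $|\Lambda_i^+|=O^*(k^{1/2})$. For each $i$, at most $C$
of the sets $\Lambda_{i'}^+$ meet $\Lambda_i^+$.
\end{lemma}

\begin{proof}
If $i<i'$, then $z_{i'}$ was not assigned at step $i$. Since $\tau=o(r)$, \eqref{eq_neigh} gives
$\dist(z_{i'},\CO(z_i,t_0))\geq cr$. Let $V_i$ be the $c'r$-neighbourhood of $\CO(z_i,t_0/2)$.
Suppose that $V_i$ meets $V_{i'}$. Then $\dist(\Phi_tz_i,\Phi_{t'}z_{i'})<2c'r$ for some
$|t|,|t'|\leq t_0/2$, and therefore $\dist(\Phi_{t-t'}z_i,z_{i'})\leq Cc'r$. For $c'$ small this
is impossible, so the sets $V_i$ are disjoint.

The orbit $\CO(z_i,t_0/2)$ projects to a minimising geodesic of length at least $t_0$. Thus
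$V_i$ contains $c/r$ disjoint balls of radius $c'r$, and its volume is at least $cr^{2d-1}$. All
the $V_i$ lie in $\{|p|\leq Cr\}$, whose volume is $O(r)$. The number of groups is therefore at
most $Cr^{2-2d}\leq Ck^{d-1}$.

A $Cr$-neighbourhood of an orbit segment of bounded length has volume $O(r^{2d-1})$. This gives
$|\Lambda_i^+|\leq Cr^{2d-1}\delta^{-2d}=O^*(k^{1/2})$. Finally, if $\Lambda_{i'}^+$ meets
$\Lambda_i^+$, then $V_{i'}$ lies in a $Cr$-neighbourhood of $\CO(z_i,5t_0)$. By disjointness
and a comparison of volumes, this happens for at most $C$ values of $i'$.
\end{proof}

The next lemma is where the second half dimension is gained.

\begin{lemma}[Low rank along a tube]\label{lem_rank}
Let $R=\lceil\hbar^{-(4d+2)\eps}\rceil$. For each $i$, there is a subspace
$W_i\subset L^2(M)$ of dimension at most $R$ such that $G\Psi_z$ is within $O(\hbar^\infty)$ of
$W_i$ for all $z\in\Lambda_i$, uniformly in $i$ and $z$.
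\end{lemma}

\begin{proof}
Let $z\in\Lambda_i$, and choose $|s|\leq t_0$ with $\dist(\Phi_{-s}z,z_i)\leq Cr$. Since $G$
commutes with $U(s)$, Lemma \ref{lem_micro} gives
\[
G\Psi_z=U(s)G\,U(-s)\Psi_z=\sum_{b\in\Lambda}(U(-s)\Psi_z,\Psi_b)\,U(s)G\Psi_b+O(\hbar^\infty).
\]
The coefficients in this sum are bounded. By Proposition \ref{prop_prop}, applied with
arbitrary $m$, and by \eqref{eq_orth}, they are $O(\hbar^\infty)$ unless $b$ belongs to
\[
A_i=\{b\in\Lambda;\ \dist(b,z_i)\leq(C+1)r\}.
\]
This set does not depend on $z$, and $|A_i|\leq C(r/\delta)^{2d}=C\hbar^{-4d\eps}$.

It remains to remove the dependence on $s$. We have
$U(s)G=\int\kappa(t-s)U(t)\,\dd t$, and $\kappa(\cdot-s)$ is a smooth function supported in
$[-2t_0,2t_0]$. Its Fourier series on this interval, truncated to $|l|\leq\hbar^{-\eps}$, has
uniform error $O(\hbar^\infty)$, independently of $s$. Hence $U(s)G$ is within
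$O(\hbar^\infty)$, in operator norm, of a linear combination of the operators
\[
G_l=\int_{-2t_0}^{2t_0}e^{\frac{\ii\pi lt}{2t_0}}U(t)\,\dd t,\qquad|l|\leq\hbar^{-\eps}.
\]
We take for $W_i$ the span of the functions $G_l\Psi_b$ with $b\in A_i$ and
$|l|\leq\hbar^{-\eps}$. Its dimension is at most $C\hbar^{-(4d+1)\eps}\leq R$.
\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Theorem \ref{th_model}]
Let $\widetilde\BG_i$ be the block of $\widetilde\BG$ made of the columns in $\Lambda_i$. Its
nonzero rows lie in $\Lambda_i^+$. By Lemmas \ref{lem_assembly} and \ref{lem_rank}, its singular
values satisfy $\sigma_1\leq2$ and $\sigma_{R+1}\leq C\hbar^m$.

{\bf Step 1.} We compress each block. Perform $2R$ steps of the Gram--Schmidt process on the
columns of $\widetilde\BG_i$, always selecting the column with the largest residual, and
stopping if all the residuals vanish. Let $\BQ_i$ be the matrix of the orthonormal vectors
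obtained. Its columns are supported in $\Lambda_i^+$.

We bound the final residuals by a determinant argument, as in \cite{DPW}. We may assume that all
$2R$ steps are performed. The norms $\pi_1\geq\dots\geq\pi_{2R}$ of the selected residuals have
as product the volume spanned by the selected columns. Therefore
\[
\pi_{2R}^{2R}\leq\pi_1\cdots\pi_{2R}\leq\sigma_1\cdots\sigma_{2R}\leq(\sigma_1\sigma_{R+1})^R.
\]
Every final residual has norm at most $\pi_{2R}\leq C\hbar^{m/2}$. If $\BG'$ denotes the matrix
with blocks $\BQ_i\BQ_i^*\widetilde\BG_i$, we deduce that
\begin{equation}\label{eq_compressed}
\|\BG'-\BG\|\leq C|\Lambda|^{1/2}\hbar^{m/2}=:\eta.
\end{equation}

{\bf Step 2.} We define $\BT$. Compute a Cholesky factorisation, with pivoting, of the small
positive semidefinite matrix
$(\BQ_i^*\widetilde\BG_i)(\BQ_i^*\widetilde\BG_i)^*=\mathbf L_i\mathbf L_i^*$. Let $\BT$ be the
concatenation of the blocks $\BQ_i\mathbf L_i$. By construction,
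\begin{equation}\label{eq_TT}
\BT\BT^*=\BG'\BG'^*.
\end{equation}
Each block has at most $2R$ columns, all supported in $\Lambda_i^+$. By Lemma \ref{lem_tubes},
$\nu\leq CRk^{d-1}$, and each row of $\BT$ or of $\BH=\BT^*\BT$ has at most $CR$ nonzero
entries. Steps 1 and 2 cost $O(R|\Lambda_i^+|^2+R^2|\Lambda_i^+|+R^3)=O^*(k)$ operations per
group, hence $O^*(k^d)$ in total. Forming $\BH$ costs $O(|\Lambda|R^2)$.

{\bf Step 3.} We prove \eqref{eq_factor}. By \eqref{eq_compressed}, \eqref{eq_TT} and Lemma
\ref{lem_micro},
\[
XX^*=B\BG^2B^*+O(\eta)=\Pi G\Pi G\Pi+O(\eta)=G^2+O(\eta).
\]
Next, $(I-B^*B)\BG=B^*(I-\Pi)GB=O(\hbar^\infty)$. Using \eqref{eq_TT} again, we find
\[
\|(I-B^*B)\BT\|=\|(I-B^*B)\BG'\|=O(\eta),
\]
and so $X^*X-\BH=\BT^*(B^*B-I)\BT=O(\eta)$. Increasing $m$ gives \eqref{eq_factor}. The
operators $XX^*$ and $X^*X$ have the same nonzero eigenvalues, and the last assertion follows
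from the min-max principle.
\end{proof}

\section{Application to the eigenvalue problem}\label{sec_application}

Three tasks remain. We must diagonalise $\BH$, tell $s_j$ from $-s_j$ although $\psi$ is even,
and find the indices.

\subsection{Diagonalising a sparse matrix}

We use the Lanczos process and Sturm bisection \cite{Parlett}, after a perturbation that splits
multiple eigenvalues.

\begin{lemma}[Sparse eigenvalue problems]\label{lem_lanczos}
Let $\BH$ be a Hermitian matrix of size $\nu$, with $\|\BH\|\leq2$ and at most $s\geq1$ nonzero
entries per row. Let $0<\eta<1$. All the eigenvalues of $\BH$, with multiplicities, can be
computed up to $3\eta$ with expected cost $O(\nu^2(s+\log(2/\eta)))$. For any computed value
$\mu$, a unit vector $\mathbf x$ with $\|(\BH-\mu)\mathbf x\|\leq3\eta\sqrt\nu$ is obtained in
$O(\nu^2)$ further operations.
\end{lemma}

\begin{proof}
Let $\BJ$ have ones on the two diagonals adjacent to the main one, and zeros elsewhere. Then
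$\|\BJ\|\leq2$. With $\mathbf e_1$ the first basis vector, the polynomial
\[
D(t)=\det\big[\mathbf e_1,(\BH+t\BJ)\mathbf e_1,\dots,(\BH+t\BJ)^{\nu-1}\mathbf e_1\big]
\]
has degree $\nu(\nu-1)/2$, since its leading coefficient is
$\det[\mathbf e_1,\BJ\mathbf e_1,\dots,\BJ^{\nu-1}\mathbf e_1]=1$. Draw $t$ uniformly among at
least $\nu^2$ equally spaced points of $(0,\eta]$. Then $D(t)\neq0$ with probability at least
$1/2$.

The Lanczos process for $\BH+t\BJ$, started at $\mathbf e_1$, produces $\nu$ orthonormal vectors
if and only if $D(t)\neq0$. If it stops earlier, we draw $t$ again. Each attempt costs
$O(\nu^2s)$. In the Lanczos basis, $\BH+t\BJ$ is a real tridiagonal matrix $\mathbf A$. Sturm
bisection finds each eigenvalue of $\mathbf A$ up to $\eta$ in $O(\nu\log(2/\eta))$ operations,
and these eigenvalues are within $2\eta$ of those of $\BH$.

If $\mathbf A-\mu$ is singular, we take a unit null vector $\mathbf y$. Otherwise
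$\|(\mathbf A-\mu)^{-1}\|\geq1/\eta$, so one column of the inverse has norm at least
$1/(\eta\sqrt\nu)$, and we normalise it to obtain $\mathbf y$. Each column costs $O(\nu)$. In
both cases $\|(\mathbf A-\mu)\mathbf y\|\leq\eta\sqrt\nu$, and we let $\mathbf x$ be the vector
with coordinates $\mathbf y$ in the Lanczos basis.
\end{proof}

\subsection{Recovering the eigenvalues of the Laplacian}

\begin{lemma}[Local spectrum]\label{lem_unfold}
Let $m\in\N$ and let $E=k^2$ be large. With expected cost $O^*(k^{2d-2})$, one can compute up to
$k^{-m}$, with multiplicities, exactly the eigenvalues $\lambda_j$ lying in some interval
centred at $E$, whose half-length is between $ak/3$ and $ak$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We first compute the distances to $E$. Let $\vartheta:\R\to[0,a]$ be the inverse
of $\psi|_{[0,a]}$, extended by constants. By \eqref{eq_psi}, it is nonincreasing and
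H\"older continuous of exponent $1/2$, and $\vartheta(\psi(s))=\min(|s|,a)$. It is evaluated to
any algebraic accuracy in $O^*(1)$ operations, by bisection and the trapezoidal rule for
$\varphi$. We apply Theorem \ref{th_model} and Lemma \ref{lem_lanczos}, and then apply
$k\vartheta$ to the computed eigenvalues. This gives the increasing rearrangement of the numbers
$\min(|\lambda_j-E|,ak)$ to any algebraic accuracy. Since $d\leq2d-2$, the expected cost is
$O^*(k^{2d-2})$.

Set $\eta=k^{-m-d-1}$. We carry out this computation for $E$ and for $E'=E+\eta$, with errors at
most $\gamma=\eta k^{-d}/10$. Let $(D_l)$ and $(D_l')$ be the two increasing lists.

{\bf Step 2.} We now find the signs of $\lambda_j-E$. Cut the first list wherever
$D_{l+1}-D_l>4\eta$, and keep the clusters that contain a value at most $ak/2$. By
\eqref{eq_weyl}, fewer than $k^d$ eigenvalues lie within $ak$ of $E$. Each cluster kept has
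therefore fewer than $k^d$ elements and diameter at most $4\eta k^d$. In particular, it is not
affected by the truncation at $ak$.

At a cut, the true distances are more than $3\eta$ apart, and replacing $E$ by $E'$ changes each
distance by at most $\eta$. The eigenvalues of a cluster thus occupy the same set $\mathcal C$
of positions in both lists.

If the cluster contains a value at most $2\eta$, all its eigenvalues are within $k^{-m}$ of $E$,
and we return $E$ with multiplicity $|\mathcal C|$. Otherwise, its eigenvalues satisfy
$|\lambda_j-E|>\eta$, and so
\[
|\lambda_j-E|-|\lambda_j-E'|=\eta\operatorname{sign}(\lambda_j-E).
\]
If $n_+$ of them lie above $E$ and $n_-$ below, it follows that
\[
\Big|\,n_+-n_--\frac1\eta\sum_{l\in\mathcal C}(D_l-D_l')\Big|\leq\frac{2\gamma k^d}{\eta}=\frac15 .
\]
Rounding gives $n_+-n_-$, and we know that $n_++n_-=|\mathcal C|$. We return $E\pm D_l$ with
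multiplicities $n_\pm$, for any one $l\in\mathcal C$. The error is at most
$4\eta k^d+\gamma\leq k^{-m}$.
\end{proof}

\subsection{Finding the indices}

Fix an even function $\widehat\rho\in C_c^\infty(\R)$, equal to $1$ near $0$ and with
sufficiently small support. We choose it to be given by an elementary formula. Let $\rho$ be its
inverse Fourier transform, and let $\Theta(x)=\int_{-\infty}^x\rho$. Then $\Theta$ tends to $0$
at $-\infty$ and to $1$ at $+\infty$, faster than any power.

We rely on two classical expansions. By \cite[Proposition 2.1]{DG}, there are constants $c_l$
such that
\begin{equation}\label{eq_DG}
\sum_j\rho(k-\sqrt{\lambda_j})\sim\sum_{l\geq0}c_lk^{d-1-l}\qquad\text{as }k\to+\infty.
\end{equation}
The heat trace satisfies $\sum_je^{-t\lambda_j}\sim\sum_{l\geq0}\mathfrak a_lt^{l-d/2}$ as
$t\to0$, where $\mathfrak a_l$ is the integral over $M$ of a universal polynomial in the
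curvature and its covariant derivatives \cite{Gilkey}.

\begin{lemma}[Smoothed counting function]\label{lem_count}
As $k\to+\infty$, we have
\[
F(k):=\sum_j\Theta(k-\sqrt{\lambda_j})=W(k)+O(1/k),\qquad
W(k):=\sum_{0\leq l\leq d/2}\frac{\mathfrak a_l\,k^{d-2l}}{\Gamma(1+d/2-l)}.
\]
\end{lemma}

\begin{proof}
The function $F$ decays rapidly at $-\infty$. Integrating \eqref{eq_DG}, we obtain
$F(k)=\sum_{q=0}^db_qk^q+b\log k+O(1/k)$ for some constants $b_q$ and $b$. Let
$f_t(x)=e^{-tx^2}$. The Fourier transform of $f_t*\rho-f_t$ is $(\widehat\rho-1)\widehat f_t$,
which is $O(t^\infty)$ in the Schwartz space as $t\to0$. Hence
\[
\sum_je^{-t\lambda_j}=\int_\R f_tF'+O(t^\infty)=\int_\R2tx\,e^{-tx^2}F(x)\,\dd x+O(t^\infty).
\]
The last integral equals
$\sum_qb_q\Gamma(1+q/2)t^{-q/2}-\frac b2(\log t+\text{const})+o(1)$. Comparing with the heat
expansion shows that $b=0$ and identifies the $b_q$.
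\end{proof}

\begin{proof}[Proof of Theorem \ref{th_window}]
We may assume that $m\geq d+2$.

{\bf Step 1.} We compute the spectrum in a slightly larger window. Choose $O(k^\eps)$ points
$E_0<\dots<E_I$ with $E_0=(k-k^\eps)^2$, $E_I=(k+k^\eps)^2$ and gaps at most $ak/4$. Apply Lemma
\ref{lem_unfold} at each $E_i$, with accuracy $k^{-m}$. Each list has $O(k^{d-1})$ entries, so
we can find $E_i'\in[E_i-1,E_i+1]$ at distance more than $2k^{-m}$ from the $i$-th list. Then
$E_i'$ is at distance more than $k^{-m}$ from the spectrum. Consequently, the entries of the
$i$-th list that lie in $(E_i',E_{i+1}')$ approximate exactly the eigenvalues in that interval.
Merging and sorting, we obtain all the eigenvalues in $\mathcal I=(E_0',E_I')$, in order and up
to $k^{-m}$.

{\bf Step 2.} It remains to find the number $n_0$ of eigenvalues below $E_0'$. Eigenvalues
outside $\mathcal I$ satisfy $|\sqrt{\lambda_j}-k|\geq k^\eps/2$. By \eqref{eq_weyl} and the
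behaviour of $\Theta$ at infinity, Lemma \ref{lem_count} gives
\[
n_0=W(k)-\sum_{\lambda_j\in\mathcal I}\Theta(k-\sqrt{\lambda_j})+O(1/k).
\]
We evaluate the right-hand side up to $o(1)$ and round it to the nearest integer. Replacing the
eigenvalues by their approximations changes the sum by $O(k^{d-m})$. The coefficients
$\mathfrak a_l$ and the values
\[
\Theta(x)=\frac12+\frac1{2\pi}\int_\R\widehat\rho(t)\,\frac{\sin tx}{t}\,\dd t,\qquad|x|\leq2k^\eps,
\]
are integrals of smooth compactly supported functions, after using the partition of unity for
the former. The trapezoidal rule with mesh $k^{-2\eps}$ computes each of them up to
$O(k^{-\infty})$ in $O^*(1)$ operations.

The expected total cost is $O^*(k^{2d-2})$, and we conclude by decreasing $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_index}]
By \eqref{eq_weyl}, $\sqrt{\lambda_n}=(n/c_M)^{1/d}+O(1)$, where
$c_M=\mathfrak a_0/\Gamma(1+d/2)$. A bounded number of applications of Theorem \ref{th_window},
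with $m$ replaced by $dm+1$, therefore produces $\lambda_n$. For the second claim, we apply the
theorem at all large integers $k\leq Cn^{1/d}$. The finitely many remaining eigenvalues are
tabulated in advance.
\end{proof}

\subsection{Eigenfunctions}

\begin{proof}[Proof of Theorem \ref{th_function}]
Since $k\simeq n^{1/d}$ below, it suffices to prove the statement with $k^{-m}$ in place of
$n^{-m}$, for $m\geq d$.

{\bf Step 1.} We first choose $k$. As $s_n=(\lambda_n-k^2)/k$ ranges over $[a/4,a/2]$, the
mirror point $2k^2-\lambda_n$ sweeps an interval of length at least $ck$. This interval contains
$O(k^{d-1})$ eigenvalues, which Theorem \ref{th_window} provides. We can thus choose $k$ such
that $s_n\in[a/4,a/2]$ and the mirror point is at distance at least $k^{-d}$ from the spectrum.
If $|\lambda_j-\lambda_n|>k^{-m}$, both $|s_j-s_n|$ and $|s_j+s_n|$ are then at least
$k^{-m-1}$. By \eqref{eq_psi},
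\begin{equation}\label{eq_gap}
|\psi(s_j)-\psi(s_n)|\geq ck^{-m-1}\qquad\text{whenever }|\lambda_j-\lambda_n|>k^{-m}.
\end{equation}

{\bf Step 2.} Let $m'$ be much larger than $m$. Theorem \ref{th_model} and Lemma
\ref{lem_lanczos} yield a number $\mu=\psi(s_n)+O(k^{-m'})$ and a unit vector $\mathbf x$ with
$\|(\BH-\mu)\mathbf x\|\leq k^{-m'}$. Set $v=\mu^{-1/2}X\mathbf x$. By \eqref{eq_factor},
\[
\|v\|=1+O(k^{-m'}),\qquad\|(G^2-\psi(s_n))v\|=O(k^{-m'}).
\]
In view of \eqref{eq_gap}, there is a unit vector $u$ in the required span with
$\|v-u\|\leq Ck^{m+1-m'}$. Both $u$ and $v$ have $H^{2d}$ norm at most $Ck^{C_d}$, because the
states in $\Lambda$ have bounded $\xi_0$. The inequality
$\|f\|_{L^\infty}\leq C\|f\|^{1/2}\|f\|_{H^{2d}}^{1/2}$ then gives
$\|v-u\|_{L^\infty}\leq k^{-m}/2$ for $m'$ large.

{\bf Step 3.} We finally tabulate $v=Bc$, where $c=\mu^{-1/2}\BT\mathbf x$. Write
$v=\sum_\alpha\chi_\alpha\varrho_\alpha^{-1/2}v_\alpha$, where $v_\alpha$ is a sum of Gaussians
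on $\R^d$. We compute $v_\alpha$ near $K_\alpha$ on a grid of spacing $\hbar^{1+\eps}$. The
terms with a given $x_0$ are negligible outside a cube of side $r$, which contains
$O^*(k^{d/2})$ grid points. On this cube, their sum is a Gaussian times a trigonometric sum over
a box of $O^*(k^{d/2})$ equally spaced frequencies. The chirp transform \cite{Bluestein},
applied in each variable, evaluates it in $O^*(k^{d/2})$ operations. There are $O^*(k^{d/2})$
values of $x_0$, so the table costs $O^*(k^d)$.

The derivatives of $v_\alpha$ of order $L$ are $O(k^{C_d+L})$. Local polynomial interpolation of
a sufficiently high fixed degree therefore recovers $v_\alpha$, and hence $v$, at any point up
to $k^{-m}/2$ in $O(1)$ operations.
\end{proof}

\section{Conclusion}

We have shown that a unit window of the Laplace spectrum of a closed manifold is described, to
all orders, by a sparse Hermitian matrix of essentially minimal size. The construction selects
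the coherent states near the characteristic set and then compresses them along the geodesic
flow. It only involves short times, which is why the global dynamics plays no role. The whole
window is computed in $k^{2d-2+\eps}$ operations, and an eigenpair of a surface in almost linear
time.

Several questions are left open. (i) Lemma \ref{lem_lanczos} uses the exact orthogonality of the
Lanczos vectors, which rounding errors destroy. We do not know whether the same bounds hold for
bit operations when eigenvalues cluster. (ii) For $d\geq3$, the exponent $2d-2$ exceeds the
exponent $d$ of the output size. The only step that costs more than $O^*(k^d)$ is the
diagonalisation of $\BH$. (iii) Our constants deteriorate as $\eps\to0$ and $m\to\infty$. For
analytic metrics, one may hope to replace $k^\eps$ by a power of $\log k$. (iv) Manifolds with
boundary or with cusps are not covered.

\appendix

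\section{Computations on Gaussian states}\label{sec_appendix}

\begin{proof}[Proof of Proposition \ref{prop_frame}]
Let $\gamma(x)=(\pi\hbar)^{-d/4}e^{-|x|^2/2\hbar}$ and $\ell=2\pi\hbar/\delta$. Fix $\alpha$,
and for $v\in L^2(M)$ set $f=\chi_\alpha\varrho_\alpha^{1/2}v$. Poisson summation in $\xi_0$
(the Walnut representation, see \cite[Chapter 6]{Groechenig}) shows that the indices of the
chart $\alpha$ contribute
\[
\chi_\alpha\varrho_\alpha^{-1/2}\sum_{j\in\Z^d}\beta_j\,f(\cdot-j\ell),\qquad
\beta_j(x)=\delta^d\sum_{x_0\in\delta\Z^d\cap K_\alpha}\gamma(x-x_0)\gamma(x-j\ell-x_0).
\]
We have $|\beta_j|\leq Ce^{-|j|^2\ell^2/4\hbar}=Ce^{-\pi^2|j|^2\hbar^{-2\eps}}$, so the terms
with $j\neq0$ add up to $O(\hbar^\infty)\|v\|$. On $\supp\chi_\alpha$, dropping the restriction
$x_0\in K_\alpha$ changes $\beta_0$ by $O(\hbar^\infty)$, and Poisson summation in $x_0$ then
gives $\beta_0=1+O(\hbar^\infty)$. The contribution of the chart is thus
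$\chi_\alpha^2v+O(\hbar^\infty)\|v\|$, and we sum over $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_local}]
In a chart, write $\Delta=g^{jl}\partial_j\partial_l+\beta\cdot\nabla$, and let
$D=-\ii\nabla_w$. On a function of the form \eqref{eq_packet}, $P$ acts by applying to $f$ the
operator
\begin{equation}\label{eq_conj}
p(x_0+\hbar^{1/2}w,\xi_0+\hbar^{1/2}D)
-\ii\hbar\,\beta(x_0+\hbar^{1/2}w)\cdot(\xi_0+\hbar^{1/2}D),
\end{equation}
with the coefficients written on the left. After subtracting $p(x_0,\xi_0)$, this is
$\hbar^{1/2}(1+|\xi_0|^2)$ times a differential operator whose coefficients, and all their
derivatives, are $O(1+|w|)$ on the support of $f$. Iterating gives \eqref{eq_power}.

Let now $v$ and $v'$ be packets at $y=(x_0,\xi_0)$ and $y'=(x_0',\xi_0')$. The decay of their
amplitudes gives \eqref{eq_orth} with the distance between the base points in place of
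$\dist(y,y')$. We may therefore assume that $x_0$ and $x_0'$ are close and, at the price of an
error $O(\hbar^\infty)$, that $v'$ is supported in both charts. A change of chart turns the
phase of $v'$ into the linear phase of the same covector, plus a remainder vanishing to second
order at $x_0'$. Divided by $\hbar$, this remainder is a real function of the rescaled variable
whose derivatives grow at most polynomially, uniformly in $\hbar$. Hence $v'$ is also a packet
in the chart of $v$. In that chart,
\begin{equation}\label{eq_integrand}
(v,v')=\int_{\R^d}e^{\ii\hbar^{-1/2}(\xi_0-\xi_0')\cdot w}\,\widetilde f(w)\,\dd w+O(\hbar^\infty),
\end{equation}
with $\widetilde f$ bounded in the Schwartz space. Integration by parts gives the bound
$C_L(1+\hbar^{-1/2}|\xi_0-\xi_0'|)^{-L}$. Combining the two bounds proves \eqref{eq_orth}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_prop}]
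We follow \cite{Hagedorn,CR}. Let $z=(\alpha,x_0,\xi_0)\in\Lambda$ and
$\Phi_tz=(x(t),\xi(t))$. For $t_0$ small, $x(t)$ stays in the interior of a fixed compact set on
which some $\widetilde\chi_\alpha\in C_c^\infty(\Omega_\alpha)$ equals $1$, at a positive
distance from its boundary. With $w=\hbar^{-1/2}(x-x(t))$, we look for
\[
\Psi_z^t(x)=\Big(\frac{\delta^2}{2\pi\hbar}\Big)^{d/2}\widetilde\chi_\alpha(x)(\pi\hbar)^{-d/4}
e^{\frac\ii\hbar(S(t)+\xi(t)\cdot(x-x(t)))}\,e^{\frac\ii2\Gamma(t)w\cdot w}
\sum_{j=0}^L\hbar^{j/2}q_j(t,w),
\]
where the $q_j$ are polynomials in $w$. At $t=0$ we take $S=0$ and $\Gamma=\ii I$, and we let
$q_j$ be the homogeneous term of degree $j$ in the Taylor expansion of
$\chi_\alpha\varrho_\alpha^{-1/2}$ at $x_0$. Then $\|\Psi_z^0-\Psi_z\|=O(\hbar^{(L+1)/2})$.

We insert this ansatz in $\ii\hbar\partial_t-P$, and expand \eqref{eq_conj} in powers of
$\hbar^{1/2}$. The terms of order $1$ vanish if $\dot S=\xi\cdot\dot x-p$, and those of order
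$\hbar^{1/2}$ vanish by Hamilton's equations. At order $\hbar$, the multiplication by a
quadratic form in $w$ disappears if
\[
\dot\Gamma+\Gamma p_{\xi\xi}\Gamma+p_{x\xi}\Gamma+\Gamma p_{\xi x}+p_{xx}=0.
\]
For $t_0$ small, this equation has a bounded solution with $\operatorname{Im}\Gamma\geq I/2$.
The remaining equations read
\[
\ii\partial_tq_j=\sum_{l=0}^j\mathcal A_l(t)q_{j-l},\qquad0\leq j\leq L,
\]
where the $\mathcal A_l$ are differential operators in $w$ with polynomial coefficients. The
operator $\mathcal A_0$ does not raise the degree, and $\mathcal A_l$ raises it by at most
$l+2$. These equations are therefore solved by polynomials $q_j$ of degree at most $3j$. The
residual is $O(\hbar^{1+(L+1)/2})$ in $L^2$, and Duhamel's formula gives
$\|U(t)\Psi_z-\Psi_z^t\|=O(\hbar^{(L+1)/2})$. We take $L=2m$.

The quantities $x,\xi,S,\Gamma$ and the coefficients of the $q_j$ solve a finite system of
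ordinary differential equations. This system is independent of $\hbar$, and its right-hand side
is smooth and involves finitely many derivatives of the metric. A Taylor method of sufficiently
high fixed order with step $\tau$ solves it up to any given power of $\hbar$, in $O(\tau^{-1})$
operations. Such errors change $\Psi_z^t$ by at most $\hbar^{-C_d}$ times their size.

Finally, let $\dist(b,\Phi_tz)\leq Cr$, and write $(\Psi_z^t,\Psi_b)$ as in
\eqref{eq_integrand}. The integrand is negligible outside a cube of side $\hbar^{-\eps}$, and on
this cube $\widetilde\chi_\alpha=1$. Its derivatives of order $j$ are $O(\hbar^{-\eps j})$, and
each of its values costs $O(1)$ operations. A composite Newton--Cotes rule of order $j$ with
mesh $\hbar^{2\eps}$ uses $O(\hbar^{-3d\eps})$ nodes and has error $O(\hbar^{\eps(j-d)})$. This
is $O(\hbar^m)$ for a large fixed $j$.
\end{proof}

\end{document}
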